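\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\T}{\Theta}
\newcommand{\eps}{\varepsilon}
\newcommand{\dg}{\partial_\infty\Gamma}
\newcommand{\sG}{\mathsf G}
\newcommand{\PO}{\mathsf{PO}}
\newcommand{\PU}{\mathsf{PU}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\PSp}{\mathsf{PSp}}
\newcommand{\PSO}{\mathsf{PSO}}
\newcommand{\calG}{\mathcal G}
\newcommand{\calA}{\mathcal A}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
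\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Almost totally geodesic planes]{Positive surface group representations preserve almost totally geodesic planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every $\T$-positive representation of a closed surface group in a classical group $\sG$ preserves a plane in the symmetric space that is totally geodesic, for a natural Finsler distance, up to an additive error depending only on $\sG$. For $\PO(p,q)$ the error is at most $\log(2+2\sqrt p)$. For every simple group with a positive structure, we prove that the energy and the least area of a $\T$-positive representation are uniformly comparable to the extremal length and the self-intersection of its geodesic current.
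\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\G$ be the fundamental group of a closed oriented surface $S$ of genus at least $2$. Two families of representations of $\G$ in higher rank Lie groups have long been known to behave like Fuchsian ones: Hitchin representations \cite{Hit,Lab06,FG} and maximal representations \cite{BIW}. Guichard--Wienhard \cite{GW} traced both to a single structure on a flag manifold, called $\T$-positivity, and found further groups that carry it. Their conjecture that $\T$-positive representations fill whole components of character varieties is now a theorem. It was proved by Beyrer--Pozzetti \cite{BP} for $\PO(p,q)$ and by Beyrer--Guichard--Labourie--Pozzetti--Wienhard \cite{BGLPW} in general, in both cases in combination with \cite{GLW}.

Positivity is a condition on the circle at infinity. It does not say what, inside the symmetric space, should replace the hyperbolic plane of a Fuchsian group. In rank two, affine spheres and maximal surfaces play this role, and their geometry is controlled by constants that do not depend on the representation \cite{BH,CTT}. In higher rank the natural candidates are the equivariant minimal surfaces, but these need not be unique \cite{SS}. The Anosov property does give a quasi-isometrically embedded plane, with constants that depend on the representation.

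This paper makes three contributions. We construct, for all classical groups, an invariant plane that is totally geodesic up to a universal error. We determine, for all groups, the energy and the least area of a positive representation up to a universal factor. Finally we describe what these uniform statements give when the representation degenerates.

\subsection*{Almost totally geodesic planes}
Up to local isomorphism, the classical simple groups with a positive structure are
\[
\PGL(n,\R),\qquad \PO(p,q)\ \ (2\le p\le q,\ q\geq 3),\qquad \PU(n,n),\ \ \PSp(2n,\R),\ \ \PSO^*(4n).
\]
In the first case the $\T$-positive representations are the Hitchin representations. In the last three cases they are the maximal representations, which include the Hitchin representations in $\PSp(2n,\R)$.

Let $X$ be the symmetric space, and let $\sigma_1(g)\ge\sigma_2(g)\geq\dots$ be the singular values of $g$ in the standard representation, normalized by $|\det g|=1$. We use the invariant Finsler distance
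\[
d(o,go)=\begin{cases}\log\sigma_1(g)&\text{for $\PGL(n,\R)$ and $\PO(p,q)$,}\\
\sum_{\sigma_j(g)\geq1}\log\sigma_j(g)&\text{for the other three groups.}\end{cases}
\]
It is bi-Lipschitz to the Riemannian distance. It is symmetric, except for $\PGL(n,\R)$ with $n\geq3$. We call a possibly asymmetric metric \emph{geodesic} if every ordered pair of points is joined by a path along which the metric is additive.

\begin{thmA}[Theorems \ref{t.PO}, \ref{t.max} and \ref{t.Hit}]\label{t.A}
For each group $\sG$ in this list there is a constant $C$ with the following property. For every closed oriented surface $S$ of genus at least $2$ and every $\T$-positive representation $\rho:\G\to\sG$, there are a continuous $\G$-invariant geodesic metric $d_\rho$ on the universal cover $\widetilde S$ and a continuous $\rho$-equivariant map $F:\widetilde S\to X$ such that
\[
\big|\,d(F(x),F(y))-d_\rho(x,y)\,\big|\le C\qquad\text{for all }x,y\in\widetilde S.
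\]
One can take $C=\log n$ for $\PGL(n,\R)$, and $C=\log(2+2\sqrt p)$ for $\PO(p,q)$.
\end{thmA}

There is no multiplicative error. The additive error depends neither on $\rho$ nor on the genus, and for $\PO(p,q)$ it does not depend on $q$.

When $d$ is symmetric, the metric $d_\rho$ is explicit. Since $\rho$ is positively ratioed \cite{BP,BGLPW}, its translation lengths are intersection numbers with a geodesic current \cite{MZ}, and $d_\rho(x,y)$ is the mass of the set of geodesics separating $x$ from $y$. Some positivity is necessary here, because the length spectrum of every symmetric length metric on $S$ is given by a current \cite[Corollary B]{MGT26}.

For Hitchin representations the metric is asymmetric, and constructing it is part of the theorem. In particular, we show that $\g\mapsto\log|\lambda_1(\rho(\g))|$ is the marked length spectrum of an asymmetric geodesic metric on $S$. This extends to every $n$ a property of the Funk metric of a convex projective surface.

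The proof has two steps. We first embed the plane \emph{isometrically} in a space of norms. We then show that these norms are uniformly close to points of $X$. For $\PO(p,q)$ the second step is a version of John's theorem whose constant depends only on $p$ (Lemma \ref{l.John}). For maximal representations the norms live on an exterior power, and we compare them with points of $X$ only along the boundary curve, using its monotonicity (Lemmas \ref{l.balanced} and \ref{l.parallel}). For Hitchin representations the difficulty is in the first step. There we replace the pencil of geodesics through a point by the geodesics tangent to a suitable circle about that point.

\subsection*{Energy and area}
Let now $\sG$ be any simple group with a $\T$-positive structure, classical or not. Fix a non-zero combination $\eta$, with non-negative coefficients, of the fundamental weights $\omega_\theta$, $\theta\in\T$, that is invariant under the opposition involution. A $\T$-positive representation $\rho$ has a current $\mu_\rho$ with $i(\mu_\rho,\g)=\eta(\rho(\g))$ for all $\g\in\G$.

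For a complex structure $J$ on $S$, let $E_\rho(J)$ be the infimum of the energies of the $\rho$-equivariant maps $\widetilde S\to X$, and let $\Area(\rho)$ be the infimum of their areas. Both refer to the Riemannian metric of $X$. We write $\EL_J(\mu)$ for the extremal length of a current $\mu$ (see Section \ref{s.energy}).

\begin{thmA}[Theorem \ref{t.energy}]\label{t.B}
There is a constant $C=C(\sG,\eta)$ such that, for every $S$, every $\T$-positive representation $\rho:\G\to\sG$ and every $J$,
\begin{align*}
C^{-1}\,\EL_J(\mu_\rho)&\le E_\rho(J)\le C\,\EL_J(\mu_\rho),\\
C^{-1}\,i(\mu_\rho,\mu_\rho)&\le\Area(\rho)\le C\,i(\mu_\rho,\mu_\rho).
\end{align*}
\end{thmA}

Up to normalization, $E_\rho(J)$ is the squared $L^2$-norm of the Higgs field. So Theorem \ref{t.B} expresses a quantity defined by Hitchin's equations in terms of cross ratios, up to a bounded factor.

\subsection*{Degenerations}
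Since the constants are uniform, both theorems survive rescaling.

\begin{corA}[Section \ref{s.deg}]\label{c.C}
Let $\rho_k:\G\to\sG$ be $\T$-positive, and suppose that $\mu_{\rho_k}/s_k$ converges to a current $\mu$, where $s_k\to\infty$.
\begin{enumerate}
\item The current $\mu$ is a measured lamination if and only if $\Area(\rho_k)=o(s_k^2)$.
\item Suppose that $\sG$ is as in Theorem \ref{t.A}, that $d$ is symmetric, and that $\eta$ is the weight defining $d$. Then $\G$ acts on an ultralimit of the spaces $(X,d/s_k)$, and the dual space of $\mu$ embeds equivariantly and isometrically in this Euclidean building.
\end{enumerate}
\end{corA}

\subsection*{Exceptional groups and other limitations}
For the exceptional groups we do not prove Theorem \ref{t.A} as stated. We obtain a plane with the same properties, but it lies in the symmetric space of a larger orthogonal group (Example \ref{e.main}(3) and Theorem \ref{t.PO}). We do not claim that $F$ is injective or that the constants are optimal, and we treat only closed surfaces.

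\subsection*{Relation with earlier work}
The closest predecessor of Theorem \ref{t.A} is due to Burger--Iozzi--Parreau--Pozzetti \cite{BIPP24}. For a maximal representation in a symplectic group over a non-Archimedean real closed field, whose current is a measured lamination, they embed the vertices of the dual tree isometrically in the building. Corollary \ref{c.C}(2) removes the hypothesis on the current, for limits of real representations of closed surface groups. Parreau \cite{Par} constructed invariant weakly convex subcomplexes for certain actions on $A_2$-buildings.

The metrics dual to currents were introduced in \cite{BIPP21} and studied in \cite{dRMG}. When $d$ is symmetric and $\rho$ is fixed, the existence of \emph{some} additive constant is an instance of coarse marked length spectrum rigidity in the spirit of \cite{Fur}. The point of Theorem \ref{t.A} is that one constant serves all representations. The zero flux condition of Section \ref{s.Hit} corresponds to the holonomy zero condition with which Reid \cite{Rei} defines asymmetric dual spaces. Our construction selects a geodesic plane in such a space.

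Theorem \ref{t.B} is modelled on Minsky's comparison between energy and extremal length for Fuchsian representations \cite{Min}. In rank two, relations between area and limit currents appear in \cite{OT}.

Several tools are borrowed. The formula in Proposition \ref{p.extremal} is that of extremal norms for the joint spectral radius \cite{RS,Bar}, and Lemma \ref{l.sharp} is Asplund averaging \cite{Asp}. Haettel \cite{Hae} showed that spaces of norms are injective hulls of symmetric spaces, and compared the two by means of John ellipsoids. The last inequality in the proof of Theorem \ref{t.energy} follows Croke--Dairbekov \cite{CD}.

\section{Preliminaries}

We use the following notation.

\smallskip
\noindent\emph{The surface}
\begin{itemize}
\item We fix an auxiliary hyperbolic metric on $S$, so that $\widetilde S=\HH$ and $\dg=\partial_\infty\HH$.
\item $\calG$ is the space of oriented geodesics $(s,t)$, from $s\in\dg$ to $t\in\dg$. The axis of $\g\ne1$ is $(\g_-,\g_+)$.
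\item $\sd_g(x)$ is the signed hyperbolic distance from $x\in\HH$ to $g\in\calG$.
\end{itemize}

\noindent\emph{Norms}
\begin{itemize}
\item For norms $N,N'$ on a finite dimensional real or complex vector space,
\[
\delta(N,N')=\sup_{v\neq0}\log\frac{N(v)}{N'(v)},\qquad d_\infty(N,N')=\max\{\delta(N,N'),\delta(N',N)\}.
\]
\item Projective transformations are represented by matrices with $|\det g|=1$. They act on norms by $gN=N\circ g^{-1}$. We write $\lambda_1(g)$ for an eigenvalue of largest modulus.
\end{itemize}

\subsection{Geodesic currents}
A \emph{geodesic current} is a $\G$-invariant Radon measure on the space of unoriented geodesics. We use the following results of Bonahon \cite{Bon}. Weighted closed curves are dense in the space of currents, and the space of projective currents is compact. The geometric intersection number extends to a continuous symmetric bilinear form $i$, and measured laminations are characterized by $i(\mu,\mu)=0$. If $\mu$ has full support, then $i(\mu,\nu)>0$ for all $\nu\ne0$.

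For $x\in\HH$ and $r\in\R$, the set
\[
C(x,r)=\{g\in\calG\mid \sd_g(x)=r\}
\]
is the graph of a rotation $R_{x,r}:\dg\to\dg$ about $x$. We choose the sign of $\sd$ so that the angle of rotation increases from $0$ to $2\pi$ as $r$ runs through $\R$. Two distinct such graphs have at most two common points, since rotations are M\"obius maps.

\begin{lem}\label{l.null}
The restriction to $C(x,r)$ of a $\G$-invariant Radon measure on $\calG$ is purely atomic.
\end{lem}
\begin{proof}
The measure defines a finite measure on $T^1S$ that is invariant under the geodesic flow. By Poincar\'e recurrence, almost every geodesic in $C(x,r)$ also lies in $C(\g x,r)$ for some $\g\ne1$. There are only countably many such geodesics.
\end{proof}

Let $\mu$ be a current with full support and no atoms, and set
\begin{equation}\label{e.dmu}
d_\mu(x,y)=\mu\{\text{geodesics separating $x$ from $y$}\}.
\end{equation}
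By Lemma \ref{l.null}, the geodesics through a given point form a null set. So $d_\mu$ is a continuous $\G$-invariant metric on $\HH$, additive along hyperbolic geodesics. Moreover $d_\mu(x,\g x)\geq i(\mu,\g)$, with equality if $x$ is on the axis of $\g$.

\subsection{Anosov and positive representations}
Let $\rho:\G\to\PGL(W)$ be projective Anosov. We need two standard facts \cite{GGKW,BPS}.
\begin{itemize}
\item There are continuous equivariant maps $\xi$ and $\xi^*$ from $\dg$ to the lines and the hyperplanes of $W$, with $\xi(t)\subset\xi^*(s)$ only when $s=t$. For $\g\neq1$, the element $\rho(\g)$ is proximal, with attracting line $\xi(\g_+)$ and repelling hyperplane $\xi^*(\g_-)$.
\item If $\g_k$ leaves every finite set, then each accumulation point of $\rho(\g_k)/\|\rho(\g_k)\|$ has image $\xi(t)$ and kernel $\xi^*(s)$ for some $s,t\in\dg$.
\end{itemize}

A representation is \emph{$\T$-positive} if it has an equivariant boundary map sending cyclically ordered tuples to positive tuples of flags \cite{GW,GLW}. We write $\omega_\theta(g)$ for the fundamental weight evaluated on the Jordan projection of $g$.

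\begin{thm}\label{t.input}
Let $\rho$ be $\T$-positive and let $\theta\in\T$.
\begin{enumerate}
\item \textup{\cite{GLW}} The representation $\rho$ is $\T$-Anosov, and its Anosov boundary map is positive.
\item \textup{\cite[Theorem A]{BGLPW}} The cross ratio associated to $\omega_\theta$ is greater than $1$ on positive quadruples.
\item \textup{\cite[Theorem 1.1]{MZ}} Consequently there is a current whose intersection with every $\g\in\G$ is $\omega_\theta(\rho(\g))+\omega_\theta(\rho(\g^{-1}))$.
\end{enumerate}
\end{thm}

Along the boundary map, (2) goes back to \cite{Lab07,MZ} for Hitchin representations and to \cite[Theorem A]{BP} for $\PO(p,q)$. The current in (3) assigns to a box of geodesics a fixed multiple of the logarithm of a symmetrized cross ratio. It therefore has full support and no atoms.

\begin{defn}\label{d.pr}
Let $W$ be a real or complex vector space with a non-degenerate bilinear form $B$, which is symmetric or alternating. We say that $\rho:\G\to\PGL(W)$ is \emph{positively ratioed on $(W,B)$} if it preserves $|B|$, it is projective Anosov, and there is a current $\mu$ with full support and no atoms such that
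\[
\log|\lambda_1(\rho(\g))|=i(\mu,\g)\qquad\text{for all }\g\in\G.
\]
In this case $\xi^*=\xi^\perp$.
\end{defn}

\begin{example}\label{e.main}
By Theorem \ref{t.input}, the definition applies in the following cases.
\begin{enumerate}
\item $\rho$ is $\T$-positive in $\PO(p,q)$, and $W=\R^{p,q}$.
\item $\rho$ is maximal in $\PU(n,n)$, $W=\bigwedge^n\C^{2n}$, and $B(u,v)=u\wedge v$.
\item $\rho$ is $\T$-positive in any simple group, $W=\bigwedge^k\mathfrak g$, and $B$ is induced by the Killing form. Here $k$ is the dimension of the unipotent radical $\mathfrak u_\T$. The highest weight of $W$ is the sum of the roots in $\mathfrak u_\T$. It is an opposition invariant positive combination of the $\omega_\theta$, $\theta\in\T$.
\end{enumerate}
\end{example}

\section{Planes in spaces of norms}\label{s.norms}

In this section we embed $(\HH,d_\mu)$ isometrically in the space of norms on $W$ (Theorem \ref{t.norms}). We first construct a $1$-Lipschitz map. The equality of the translation lengths then forces it to be isometric.

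\subsection{Extremal norms}

\begin{prop}\label{p.extremal}
Let $\rho:\G\to\PGL(W)$ be projective Anosov. Let $D$ be a symmetric $\G$-invariant metric on $\HH$ such that $\log|\lambda_1(\rho(\g))|\le D(x,\g x)$ for all $x$ and $\g$. Then there is an equivariant family of norms $(N_x)_{x\in\HH}$ on $W$ with $d_\infty(N_x,N_y)\le D(x,y)$.
\end{prop}

\begin{proof}
Fix a point $x_0$ and a norm $|\cdot|$. We claim that $\|\rho(\g)\|e^{-D(x_0,\g x_0)}$ is bounded. Otherwise it tends to infinity along a sequence $\g_k$, and we may assume that $\rho(\g_k)/\|\rho(\g_k)\|$ converges to an operator $T$ with image $\xi(t)$ and kernel $\xi^*(s)$. For every $a\in\G$ the hypothesis gives
\[
|\tr\rho(\g_ka)|\le \dim W\cdot e^{D(x_0,ax_0)}\,e^{D(x_0,\g_kx_0)}.
\]
Hence $\tr(T\rho(a))=0$, that is, $\xi(at)\subset\xi^*(s)$. So $at=s$ for all $a\in\G$, which is absurd.

By the claim,
\[
N_x(v)=\sup_{\g\in\G}\,e^{-D(x,\g x_0)}\,|\rho(\g)^{-1}v|
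\]
is finite, and so it is a norm. The family is equivariant, and the triangle inequality gives $N_x\le e^{D(x,y)}N_y$.
\end{proof}

The bound in the claim depends on $\rho$, but it does not appear in the conclusion. This is why our estimates are uniform.

\subsection{Self-dual norms}
Let $(W,B)$ be as in Definition \ref{d.pr}. The dual of a norm $N$ is $N^*(v)=\sup\{|B(u,v)|: N(u)\le1\}$. Duality is an involution that reverses inequalities and satisfies $\delta(N^*,N'^*)=\delta(N',N)$. In particular $\delta=d_\infty$ on self-dual norms.

\begin{lem}\label{l.sharp}
There is a map $N\mapsto N^\sharp$ from norms to self-dual norms that is $1$-Lipschitz for $d_\infty$ and commutes with all linear maps preserving $|B|$.
\end{lem}

\begin{proof}
The map $M(N)=\big(\tfrac12(N^2+N^{*2})\big)^{1/2}$ is equivariant and $1$-Lipschitz. By the Cauchy--Schwarz inequality,
\[
|B(u,v)|\le\tfrac12\big(N(u)N^*(v)+N^*(u)N(v)\big)\le M(N)(u)\,M(N)(v),
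\]
so $M(N)^*\le M(N)$. The iterates $N_k=M^k(N)$, $k\geq1$, therefore decrease, and $N_k\geq N_k^*\geq N_1^*$. They converge for $d_\infty$ to a norm $N^\sharp$. This norm is fixed by $M$, which means that it is self-dual.
\end{proof}

\begin{thm}\label{t.norms}
Let $\rho$ be positively ratioed on $(W,B)$, with current $\mu$. There is an equivariant family of self-dual norms $(N_x)_{x\in\HH}$ such that
\[
d_\infty(N_x,N_y)=d_\mu(x,y).
\]
Moreover, if $x,y$ lie in this order on the geodesic $(a,b)$, and if $u\in\xi(a)$ and $v\in\xi(b)$, then
\begin{equation}\label{e.calib}
N_x(v)=e^{d_\mu(x,y)}N_y(v)\qquad\text{and}\qquad N_x(u)N_x(v)=|B(u,v)|.
\end{equation}
\end{thm}

\begin{proof}
Proposition \ref{p.extremal} and Lemma \ref{l.sharp} give an equivariant family of self-dual norms with $d_\infty(N_x,N_y)\le d_\mu(x,y)$. The opposite inequality will follow from \eqref{e.calib}. The family is continuous and axes are dense in $\calG$, so it suffices to prove \eqref{e.calib} when $(a,b)=(\g_-,\g_+)$.

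Put $\ell=i(\mu,\g)$. For large $k$ we have $d_\mu(x,y)+d_\mu(y,\g^kx)=k\ell$. Since $v$ is an eigenvector of $\rho(\g)$ whose eigenvalue has modulus $e^\ell$,
\[
N_x(v)\le e^{d_\mu(x,y)}N_y(v)\le e^{k\ell}N_{\g^kx}(v)=N_x(v).
\]
This proves the first identity.

For the second, note that $N_x(\rho(\g)^kw)=N_{\g^{-k}x}(w)\le e^{k\ell}N_x(w)$ for all $w$. So the operators $\lambda_1(\rho(\g))^{-k}\rho(\g)^k$ have norm at most $1$. For non-zero $u$ and $v$, they converge to the projection $w\mapsto B(u,w)v/B(u,v)$, whose norm is $N_x(u)N_x(v)/|B(u,v)|$ by self-duality. A non-zero projection has norm at least $1$, and the identity follows.
\end{proof}

\subsection{Equivariant selection}
To pass from norms to the symmetric space, it will be enough to argue at one point at a time.

\begin{lem}\label{l.select}
Let $\Phi:\HH\times X\to\R$ be continuous, $\G$-invariant, and convex along the Riemannian geodesics of $X$. If $\inf_P\Phi(x,P)<c$ for every $x$, then there is a smooth equivariant map $F:\HH\to X$ with $\Phi(x,F(x))<c$ for every $x$.
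\end{lem}

\begin{proof}
Choose finitely many small discs $U_j\subset\HH$ whose translates cover $\HH$, and points $P_j\in X$ with $\Phi(\cdot,P_j)<c$ on $U_j$. Take an invariant smooth partition of unity subordinate to the discs $\g U_j$. Let $F(x)$ be the Riemannian center of mass \cite{Kar} of the points $\rho(\g)P_j$ with the corresponding weights. It lies in their closed convex hull, so $\Phi(x,F(x))<c$.
\end{proof}

For a non-zero vector $v$ in a linear representation, the function $P\mapsto\log|v|_P$ is convex on $X$. We will apply the lemma to suprema of such functions.

\section{Planes for positive representations in $\PO(p,q)$}

Let $Q$ be the bilinear form of $\R^{p,q}$. The symmetric space $X$ is the set of self-dual Euclidean norms $|\cdot|_P$, and $d=d_\infty$ on $X$. Each $P\in X$ gives an orthogonal splitting $v=v_++v_-$, with $v_+$ in a subspace of dimension $p$, such that $Q(u,v)=\langle u_+,v_+\rangle-\langle u_-,v_-\rangle$.

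\begin{lem}\label{l.John}
For every self-dual norm $N$ on $\R^{p,q}$ there is a point $P\in X$ with
\[
d_\infty(|\cdot|_P,N)\le\tfrac12\log(1+2\sqrt p).
\]
\end{lem}

\begin{proof}
Let $K$ be the unit ball of $N$. By self-duality, $|Q|\le1$ on $K\times K$. The function $P\mapsto\max_{v\in K}|v|_P^2$ is proper on $X$. Let $P$ be a minimum point and $r$ the minimum value.

Tangent vectors at $P$ are the symmetric matrices $Z=\left(\begin{smallmatrix}0&z^t\\z&0\end{smallmatrix}\right)$, and the derivative of $|e^{\tau Z}v|^2$ at $\tau=0$ is $4\langle zv_+,v_-\rangle$. By minimality there is a probability measure $\nu$ on $\{v\in K:|v|^2=r\}$ with $\int v_-v_+^t\,d\nu=0$. Put $\Sigma_\pm=\int v_\pm v_\pm^t\,d\nu$. The mixed term vanishes when we expand $Q^2$, so
\[
1\geq\iint Q(u,v)^2\,d\nu(u)\,d\nu(v)=\tr(\Sigma_+^2)+\tr(\Sigma_-^2)\geq\frac{(\tr\Sigma_+)^2}{p}.
\]
It follows that
\[
r=\tr\Sigma_++\tr\Sigma_-=2\tr\Sigma_+-\int Q(v,v)\,d\nu\le2\sqrt p+1.
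\]
Thus $\delta(|\cdot|_P,N)\le\frac12\log(1+2\sqrt p)$. Both norms are self-dual, so this is also their distance $d_\infty$.
\end{proof}

\begin{thm}\label{t.PO}
Let $\rho:\G\to\PO(p,q)$ be positively ratioed on $\R^{p,q}$, with current $\mu$. This holds in particular if $\rho$ is $\T$-positive. Then there is a smooth equivariant map $F:\HH\to X$ such that, for all $x$ and $y$,
\[
|d(F(x),F(y))-d_\mu(x,y)|\le\log(2+2\sqrt p).
\]
\end{thm}

\begin{proof}
Let $(N_x)$ be given by Theorem \ref{t.norms}, and put $\Phi(x,P)=\delta(|\cdot|_P,N_x)$. Lemmas \ref{l.John} and \ref{l.select} give a map $F$ with $d_\infty(|\cdot|_{F(x)},N_x)<\frac12\log(2+2\sqrt p)$. The triangle inequality concludes the proof.
\end{proof}

\section{Planes for maximal representations}

Let $V=\C^{2n}$ carry a Hermitian form of signature $(n,n)$, and let $X$ be the symmetric space of $\PU(n,n)$. Each $P\in X$ defines Hermitian norms $|\cdot|_P$ on $V$ and on $W=\bigwedge^nV$, and $d$ is the distance $d_\infty$ between the norms on $W$. We normalize the volume form so that orthonormal bases have volume of modulus $1$.

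A maximal representation $\rho$ has a continuous boundary map $t\mapsto L(t)$ to the Lagrangians of $V$, that is, to the isotropic $n$-planes, and $\xi(t)=\bigwedge^nL(t)$. The Lagrangians transverse to $L(b)$ form an affine chart, modelled on the Hermitian matrices. Positivity means that, for every $b$, the restriction of $L$ to $\dg\setminus\{b\}$ is strictly monotone in this chart \cite{BIW,GW}.

Let $(N_x)$ be the family of norms on $W$ from Theorem \ref{t.norms}.

\begin{defn}
A point $P\in X$ is \emph{$C$-adapted} to $x\in\HH$ if $|v|_P\le C\,N_x(v)$ for all $t\in\dg$ and all $v\in\xi(t)$.
\end{defn}

Denote by $t^x$ the other end of the geodesic from $t$ through $x$. If $v\in\xi(t)$ and $u\in\xi(t^x)$ are unit vectors for $N_x$, then \eqref{e.calib} gives $1=|u\wedge v|\le|u|_P|v|_P$. So a $C$-adapted point satisfies
\begin{equation}\label{e.twosided}
C^{-1}N_x(v)\le|v|_P\le C\,N_x(v)\qquad\text{for all }t\text{ and all }v\in\xi(t).
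\end{equation}
Moreover, the product of the sines of the principal angles between $L(t)$ and $L(t^x)$ equals $|u\wedge v|/(|u|_P|v|_P)\geq C^{-2}$. Hence
\begin{equation}\label{e.transv}
\text{both projections of }V=L(t)\oplus L(t^x)\text{ have $P$-norm at most }C^2.
\end{equation}

We proceed in two steps. We first show that adapted points exist, with $C$ depending only on $n$. We then estimate the distance between them.

\subsection{Step 1: existence of adapted points}
Fix $P\in X$, and choose orthonormal bases of the positive and negative subspaces that it determines. Lagrangians are then the graphs of unitary matrices $u$. The Cayley transform $H=i(1+u)(1-u)^{-1}$ is an affine chart for the Lagrangians transverse to $u=1$. It sends an eigenvalue $e^{i\theta}$ to $-\cot(\theta/2)$. Along any path,
\begin{equation}\label{e.Cayley}
-i\,u'u^{-1}=2(H+i)^{-1}H'(H-i)^{-1},
\end{equation}
which is positive semi-definite when $H'$ is.

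\begin{lem}\label{l.balanced}
Let $M=2n^2+1$. There is $\theta_0=\theta_0(n)>0$ with the following property. Let $u_1,\dots,u_m$, with $m\le M$, represent distinct points of the curve $L$. Suppose that $\|\sum\nu_ju_j\|\le\frac1{2M}$ for some probability vector $\nu$. Then, for some $j$ and $k$, all eigenvalues of $u_ku_j^{-1}$ have arguments in $[\theta_0,2\pi-\theta_0]$.
\end{lem}

\begin{proof}
The hypothesis forces $m\geq2$. Number the points so that $\nu_1\geq1/M$, choose the bases so that $u_1=1$, and order the other points so that $H_2<\dots<H_m$. Let $k$ be a weighted median of $2,\dots,m$. Then both sets $\{1,\dots,k\}$ and $\{k,\dots,m,1\}$ have mass at least $(1+\nu_1)/2$.

Let $0<\theta_1\le\dots\le\theta_n<2\pi$ be the arguments of the eigenvalues of $u_k$. We bound $\theta_1$ from below. The bound on $2\pi-\theta_n$ follows by inverting all the $u_j$ and reversing the order.

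In the chart, follow the ray $H_2-\tau\,\mathrm{Id}$ in from $\tau=\infty$, and then the segments joining $H_2,\dots,H_k$. By \eqref{e.Cayley}, this gives a piecewise smooth path $u:[0,1]\to\mathsf U(n)$ from $1$ to $u_k$, passing through $u_2,\dots,u_{k-1}$, with
\[
u'=iAu,\qquad A\geq0,\qquad\int_0^1\tr A=\theta_1+\dots+\theta_n\le2\pi n.
\]
Let $\alpha$ be the least eigenvalue of $\bar A=\int_0^1A$, and let $w$ be a corresponding unit eigenvector.

\emph{We first bound $\alpha$ from below.} Since $|Aw|^2\le\tr A\cdot\langle Aw,w\rangle$, we have for all $\tau$
\[
|u(\tau)^{-1}w-w|\le\int_0^1|Aw|\le\sqrt{2\pi n\alpha}.
\]
So $\re\langle u_jw,w\rangle\geq1-\sqrt{2\pi n\alpha}$ for $j\le k$, and this quantity is at least $-1$ for the other indices. Therefore
\[
\frac1{2M}\geq\sum_j\nu_j\re\langle u_jw,w\rangle\geq\nu_1-\sqrt{2\pi n\alpha}\geq\frac1M-\sqrt{2\pi n\alpha},
\]
and $\alpha\geq(8\pi nM^2)^{-1}$.

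\emph{We now compare $\theta_1$ with $\alpha$.} For $\lambda\in[0,1]$, solve $y_\lambda'=i\lambda Ay_\lambda$ with $y_\lambda(0)=1$, and put $U(\lambda)=y_\lambda(1)$. This is an analytic path from $1$ to $u_k$, with $\det U(\lambda)=e^{i\lambda\tr\bar A}$ and
\[
-i\,U^{-1}\frac{dU}{d\lambda}=\int_0^1y_\lambda^{-1}Ay_\lambda\geq0.
\]
List all the real arguments of the eigenvalues of $U(\lambda)$, with multiplicity, as a non-decreasing sequence $(\theta_j(\lambda))_{j\in\Z}$. There is exactly one way to index this sequence so that $\theta_1(\lambda)+\dots+\theta_n(\lambda)=\lambda\tr\bar A$. Each $\theta_j(\lambda)$ is continuous. It is non-decreasing in $\lambda$, by the last display and first order perturbation theory. Also $\theta_1(1)=\theta_1$.

For small $\lambda$ we have $-i\log U(\lambda)=\lambda\bar A+O(\lambda^2)$, with constants depending only on $n$, because $\int\|A\|\le2\pi n$. Hence
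\[
\theta_1\geq\theta_1(\lambda)\geq\lambda\alpha-O(\lambda^2).
\]
A choice of $\lambda$ depending only on $n$ gives the required bound.
\end{proof}

\begin{prop}\label{p.adapted}
There is a constant $C=C(n)$ such that every $x\in\HH$ has a $C$-adapted point.
\end{prop}

\begin{proof}
Let $v_t\in\xi(t)$ be a unit vector for $N_x$, and put
\begin{equation}\label{e.Phi}
\Phi(x,P)=\max_{t\in\dg}\log|v_t|_P.
\end{equation}
This is non-negative, because $|v_t\wedge v_{t^x}|=1$. So for any $P_0\in X$ and $\eps>0$, the function $\Phi(x,\cdot)+\eps\dist(\cdot,P_0)$ has a minimum point $P$. Here $\dist$ is the Riemannian distance.

Represent $L(t)$ by a unitary matrix $u(t)$ at $P$. For $Z=\left(\begin{smallmatrix}0&z^*\\z&0\end{smallmatrix}\right)$, the derivative of $\log|e^{\tau Z}v_t|_P$ at $\tau=0$ is $\re\tr(z^*u(t))$. Consider the matrices $u(t)$ for which $t$ realizes the maximum in \eqref{e.Phi}. By minimality, their convex hull contains a matrix of norm $O(\eps)$. By Carath\'eodory's theorem, this matrix is a convex combination of at most $M$ of them.

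If $\eps$ is small enough, Lemma \ref{l.balanced} applies. It gives parameters $s,t$ realizing the maximum and such that
\[
|v_s\wedge v_t|=e^{2\Phi(x,P)}\left|\det\frac{u(s)-u(t)}2\right|\geq e^{2\Phi(x,P)}\sin^n(\theta_0/2).
\]
The left hand side is at most $1$, since $N_x$ is self-dual. This bounds $\Phi(x,P)$ in terms of $n$.
\end{proof}

\subsection{Step 2: the distance between adapted points}
Fix a geodesic $(a,b)$. Choose coordinates $V=\C^n\oplus\C^n$ in which $L(a)$ and $L(b)$ are the two summands and the Hermitian form is $(e,f)\mapsto2\im\langle f,e\rangle$. A point of $X$ for which the summands are orthogonal has the form
\[
|(e,f)|^2_P=\langle pe,e\rangle+\langle p^{-1}f,f\rangle
\]
for a positive definite matrix $p$.

On one of the two open arcs from $a$ to $b$, which we call $I$, the Lagrangian $L(t)$ is the graph of a positive definite matrix $S_t$. On the other arc it is the graph of $-T_t$, with $T_t$ positive definite. Both $S_t$ and $T_t$ increase from $0$ to $\infty$ as $t$ goes from $a$ to $b$. We regard $p$, $S_t$ and $T_t$ as Hermitian forms on $L(a)$, and write $p[e]=\langle pe,e\rangle$. For $x$ on $(a,b)$ define
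\[
m_x(e)=\sup_{t\in I}\ \min_{e=e'+e''}\big(S_t[e']+T_{t^x}[e'']\big).
\]
When $x$ moves towards $b$, so does $t^x$. Hence
\begin{equation}\label{e.monotone}
m_x\le m_y\qquad\text{if $x,y$ lie in this order on $(a,b)$.}
\end{equation}

\begin{lem}\label{l.parallel}
Let $P$ be $C$-adapted to a point $x$ of $(a,b)$, and suppose that $L(a)$ and $L(b)$ are $P$-orthogonal. Then $c^{-1}p[e]\le m_x(e)\le c\,p[e]$ for all $e$, where $c$ depends only on $n$ and $C$.
\end{lem}

\begin{proof}
After a change of coordinates we may assume that $p=\mathrm{Id}$. Let $|e|=1$. By \eqref{e.transv} we can write $(e,0)=(e',S_te')+(e'',-T_{t^x}e'')$, with both summands of norm at most $C^2$. So $m_x(e)\le C^4$.

For the lower bound put $\eps=m_x(e)$. Let $e=e'(t)+e''(t)$ be the minimizing decomposition, which depends continuously on $t$. As $t$ runs through $I$, the form $S_t$ increases from $0$ to $\infty$, while $T_{t^x}$ decreases from $\infty$ to $0$. Both $S_t[e'(t)]$ and $T_{t^x}[e''(t)]$ are at most $\eps$. So $e''(t)$ travels from $0$ to $e$.

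Choose $K=K(n,C)$ such that, among any $K$ unit vectors of $\C^n$, two are at distance at most $1/(2C^2)$. Choose $t_0<\dots<t_K$ in $I$ with $\re\langle e''(t_j),e\rangle=\frac14+\frac j{2K}$, and set
\[
z_j=e''(t_j)-e''(t_{j-1})=e'(t_{j-1})-e'(t_j),\qquad 1\le j\le K.
\]
Then $|z_j|\geq1/(2K)$. The two expressions for $z_j$ and monotonicity give
\[
T_{t^x}[z_j]\le4\eps\ \text{ for }t\geq t_j,\qquad S_t[z_j]\le4\eps\ \text{ for }t\le t_{j-1}.
\]
The squared distance from $(z,0)$ to the graph of $\pm S$ is $\langle S^2(1+S^2)^{-1}z,z\rangle$, which is at most $S[z]$ when $S\geq0$.

Let $w_j=(z_j/|z_j|,0)$. Choose $j<k$ with $|w_j-w_k|\le1/(2C^2)$, and take $t=t_j$. Then $w_j$ is within $4K\sqrt\eps$ of $L(t^x)$, and $w_k$ is within $4K\sqrt\eps$ of $L(t)$. By \eqref{e.transv},
\[
1=|w_j|\le C^2\big(\dist(w_j,L(t))+\dist(w_j,L(t^x))\big)\le\tfrac12+8C^2K\sqrt\eps.
\]
Hence $\eps\geq(16C^2K)^{-2}$.
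\end{proof}

\begin{prop}\label{p.distance}
If $P$ and $P'$ are $C$-adapted to $x$ and $y$ respectively, then $|d(P,P')-d_\mu(x,y)|$ is bounded in terms of $n$ and $C$.
\end{prop}

\begin{proof}
Let $x,y$ lie in this order on $(a,b)$. Applying \eqref{e.calib} and \eqref{e.twosided} to a vector of $\xi(b)$ gives $d(P,P')\geq d_\mu(x,y)-2\log C$.

We turn to the upper bound. The pairs of Lagrangians satisfying \eqref{e.transv} at a given point form a compact set, and $\PU(n,n)$ is transitive on transverse pairs. So we can move $P$ and $P'$ by a bounded distance to make $L(a)$ and $L(b)$ orthogonal for both. This increases $C$ by a bounded factor.

Let $p,p'$ be the corresponding forms on $L(a)$, and let $\kappa_1,\dots,\kappa_n$ be the eigenvalues of $p'$ relative to $p$. Then $d(P,P')=\frac12\sum|\log\kappa_j|$. Lemma \ref{l.parallel} and \eqref{e.monotone} give $p\le c^2p'$, so $\kappa_j\geq c^{-2}$. For a non-zero $u\in\xi(a)$ we have
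\[
\tfrac12\sum_j\log\kappa_j=\log\frac{|u|_{P'}}{|u|_P}\le d_\mu(x,y)+2\log C,
\]
by \eqref{e.twosided} and Theorem \ref{t.norms}. Therefore $d(P,P')\le d_\mu(x,y)+2\log C+2n\log c$.
\end{proof}

\begin{thm}\label{t.max}
Let $\sG$ be $\PU(n,n)$, $\PSp(2n,\R)$ or $\PSO^*(4n)$. There is a constant $C=C(n)$ such that every maximal representation $\rho:\G\to\sG$, with current $\mu$, admits a smooth equivariant map $F$ from $\HH$ to the symmetric space of $\sG$ with $|d(F(x),F(y))-d_\mu(x,y)|\le C$.
\end{thm}

\begin{proof}
For $\PU(n,n)$, apply Lemma \ref{l.select} to the function \eqref{e.Phi}, and use Propositions \ref{p.adapted} and \ref{p.distance}.

The other two groups embed in $\PU(n,n)$ and $\PU(2n,2n)$, and these embeddings preserve maximality. In each case there is an antilinear map $\iota$ of $V$, with $\iota^2=\pm1$, that preserves every $L(t)$. It induces an isometric involution of $X$ whose fixed set is the symmetric space of $\sG$. Since $\iota$ multiplies each vector of $\xi(t)$ by a scalar of modulus $1$, we have $\Phi(x,\iota P)=\Phi(x,P)$. By convexity, the midpoint of an adapted point $P$ and of $\iota P$ is adapted. So Lemma \ref{l.select} applies in the fixed set.
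\end{proof}

\section{Planes for Hitchin representations}\label{s.Hit}

Let $\rho:\G\to\PGL(n,\R)$ be Hitchin. We identify $X$ with the set of Euclidean norms on $\R^n$ whose unit ball has volume $1$. Then $d=\delta$.

In \eqref{e.calib}, a point $x$ is paired with the geodesics through $x$, that is, with $C(x,0)$. Without an invariant bilinear form this choice is obstructed by one real number, the flux defined below. We remove the obstruction by using $C(x,r)$ for a suitable $r$. The same device selects the optimal rotation in transport problems on the circle \cite{DSS}.

\subsection{The flux of a rotation}
Identify $\dg$ with $\R/2\pi\Z$, and lift $\calG$ to the strip $\{s<t<s+2\pi\}$. Choose unit vectors $v(t)\in\xi(t)$ and unit linear forms $\varphi(s)$ with kernel $\xi^*(s)$. Their signs will play no role. Put $c(s,t)=\log|\varphi(s)(v(t))|$. By Theorem \ref{t.input}(2), for every rectangle in the strip,
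\[
m\big([s,s']\times[t,t']\big):=c(s,t)+c(s',t')-c(s,t')-c(s',t)>0.
\]
We call this expression the \emph{mixed difference} of $c$ over the rectangle. It defines a $\G$-invariant Radon measure $m$ on $\calG$ with full support. Since $c$ is continuous, horizontal and vertical lines are null. By Lemma \ref{l.null}, the graphs of rotations are null as well.

Let $R=R_{x,r}$ be a rotation, lifted so that $s<R(s)<s+2\pi$. Let $A_R^+$ and $A^-_R$ be the parts of the strip above and below its graph. Define
\[
G_R(s,t)=m\big(A^+_R\cap\{s'\geq s,\ t'\le t\}\big)+m\big(A^-_R\cap\{s'\le s,\ t'\geq t\}\big).
\]
This is the mass of the triangle bounded by the graph and by the horizontal and vertical segments issuing from $(s,t)$. The function $G_R$ is continuous, periodic and non-negative, and it vanishes on the graph. Its mixed difference over a rectangle is minus the mass of the rectangle. So $c+G_R$ has vanishing mixed differences, and
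\begin{equation}\label{e.potential}
c(s,t)+G_R(s,t)=f_R(s)+g_R(t)
\end{equation}
for continuous functions $f_R,g_R:\R\to\R$, unique up to adding opposite constants. By periodicity, the \emph{flux}
\[
\kappa(R)=f_R(s+2\pi)-f_R(s)=g_R(t)-g_R(t+2\pi)
\]
does not depend on $s$ or $t$.

Let $\hat R$ be a second rotation, and let $\chi=\mathbf 1_{A^-_{\hat R}}-\mathbf 1_{A^-_R}$. From the definition,
\[
(G_{\hat R}-G_R)(s,t)=\int\chi(s',t')\,\big(\mathbf 1_{s'\le s}-\mathbf 1_{t'\le t}\big)\,dm(s',t').
\]
Therefore, for $s_0<s_1$,
\begin{equation}\label{e.increment}
(f_{\hat R}-f_R)(s_1)-(f_{\hat R}-f_R)(s_0)=\int_{\{s_0\le s'\le s_1\}}\chi\,dm.
\end{equation}
So $f_{\hat R}-f_R$ is strictly increasing where $\hat R>R$ and strictly decreasing where $\hat R<R$. Moreover, $\kappa(\hat R)-\kappa(R)$ is the signed mass of the region of $\calG$ between the two graphs.

\begin{lem}\label{l.radius}
For each $x\in\HH$ there is a unique $r(x)\in\R$ such that $R_x:=R_{x,r(x)}$ has zero flux. The function $r$ is $\G$-invariant and bounded. For $x\neq y$ we have
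\begin{enumerate}
\item $|r(x)-r(y)|<d_{\HH}(x,y)$;
\item $R_x$ and $R_y$ agree at exactly two points of $\dg$, and their derivatives differ at both.
\end{enumerate}
\end{lem}

\begin{proof}
The function $r\mapsto\kappa(R_{x,r})$ is continuous and strictly increasing. It is onto, because each end of the annulus $\calG$ contains infinitely many disjoint $\G$-translates of some open set, and so has infinite mass. This gives existence and uniqueness.

The flux vanishes exactly when $\varphi$ and $v$ can be rescaled on $\dg$ so that $|\varphi(s)(v(t))|=e^{-G_R(s,t)}$. This condition is $\G$-invariant, and hence so is $r$.

Two distinct rotations with zero flux cannot have nested graphs, since $m$ has full support. If $r(y)-r(x)\geq d_{\HH}(x,y)$, then $\sd_g(x)<r(x)$ implies $\sd_g(y)<r(y)$, and the graphs are nested. This proves (1). In particular $r$ is continuous, and it is bounded because $S$ is compact.

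For the same reason, $R_y-R_x$ takes both signs. So the M\"obius map $R_x^{-1}R_y$ has two fixed points on the circle and is not the identity. It is therefore hyperbolic, which proves (2).
\end{proof}

\subsection{The metric}
Write $f_x=f_{R_x}$ and $g_x=g_{R_x}$. These are functions on $\dg$. Put $\varphi_x(s)=e^{-f_x(s)}\varphi(s)$ and $v_x(t)=e^{-g_x(t)}v(t)$. By \eqref{e.potential},
\begin{equation}\label{e.contact}
|\varphi_x(s)(v_x(t))|\le1,\qquad\text{with equality when }t=R_x(s).
\end{equation}
The forms $\varphi(s)$ span the dual of $\R^n$, since $\rho$ is irreducible \cite{Lab06}. So
\[
N_x(w)=\max_{s\in\dg}|\varphi_x(s)(w)|
\]
is a norm. We fix the additive constant in $f_x$ by requiring that its unit ball have volume $1$. The family $(N_x)$ is then independent of all choices, and so it is equivariant. Define
\[
d_\rho(x,y)=\delta(N_x,N_y).
\]

\begin{thm}\label{t.Hit}
The function $d_\rho$ is a continuous $\G$-invariant geodesic metric on $\HH$, possibly asymmetric. For all $\g\ne1$ we have $\min_xd_\rho(x,\g x)=\log|\lambda_1(\rho(\g))|$. There is a continuous equivariant map $F:\HH\to X$ such that
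\[
|d(F(x),F(y))-d_\rho(x,y)|\le\log n.
\]
\end{thm}

\begin{proof}
We first show that
\begin{equation}\label{e.dformula}
d_\rho(x,y)=\max_{s}\,(f_y-f_x)(s).
\end{equation}
The inequality $\le$ is immediate, since $\varphi_x=e^{f_y-f_x}\varphi_y$. For the other one, fix $s$ and let $w=v_y(R_y(s))$. By \eqref{e.contact}, we have $N_y(w)=1$ and $N_x(w)\geq e^{(f_y-f_x)(s)}$.

The triangle inequality is clear. Since the unit balls have equal volume, $d_\rho(x,y)\geq0$, with equality only if $N_x=N_y$. By \eqref{e.dformula}, the sum $d_\rho(x,y)+d_\rho(y,x)$ is the oscillation of $f_y-f_x$. By \eqref{e.increment}, this oscillation is positive for $x\ne y$ and tends to $0$ as $y\to x$. So $d_\rho$ is a continuous metric.

\emph{The metric is geodesic.} Let $x\neq y$. By \eqref{e.increment} and Lemma \ref{l.radius}(2), the maximum in \eqref{e.dformula} is attained at the unique $s$ where $R_y-R_x$ changes sign from positive to negative. This $s$ is characterized by
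\begin{equation}\label{e.argmax}
R_y(s)=R_x(s)\qquad\text{and}\qquad R_y'(s)<R_x'(s).
\end{equation}
For $g=(s,t)\in\calG$ consider the closed set
\[
\Lambda_g=\{z\in\HH\mid R_z(s)=t\}=\{z\in\HH\mid\sd_g(z)=r(z)\}.
\]
Along each geodesic perpendicular to $g$, the function $\sd_g-r$ is strictly monotone and onto, by Lemma \ref{l.radius}. So $\Lambda_g$ is a continuous graph over $g$, and in particular a line.

The function $z\mapsto R_z'(s)$ is continuous on this line, and injective by Lemma \ref{l.radius}(2). Orient $\Lambda_g$ so that this function decreases. By \eqref{e.argmax}, whenever $z$ precedes $z'$ on $\Lambda_g$,
\[
d_\rho(z,z')=f_{z'}(s)-f_z(s).
\]
So $d_\rho$ is additive along $\Lambda_g$. Given $x\ne y$, choose $s$ as in \eqref{e.argmax} and take $g=(s,R_x(s))$. Then $x$ precedes $y$ on $\Lambda_g$, as required.

\emph{The map $F$.} Let $F(x)$ be the norm of the John ellipsoid of the unit ball of $N_x$, rescaled to volume $1$. This is continuous and equivariant. The numbers $\delta(F(x),N_x)$ and $\delta(N_x,F(x))$ are non-negative, and by John's theorem their sum is at most $\frac12\log n$. The estimate follows from the triangle inequality.

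\emph{Translation lengths.} By the estimate, $d_\rho(x,\g^kx)/k$ tends to $\log|\lambda_1(\rho(\g))|$. So this number is at most $d_\rho(x,\g x)$. The line $\Lambda_g$ with $g=(\g_-,\g_+)$ is $\g$-invariant. Since $R_{\g z}=\g R_z\g^{-1}$, we have $R'_{\g z}(\g_-)<R'_z(\g_-)$ on it, so $\g$ moves its points forward. By additivity, equality holds for $x\in\Lambda_g$.
\end{proof}

This completes the proof of Theorem \ref{t.A}.

\section{Energy and area of positive representations}\label{s.energy}

Let $\sG$ be any simple group with a $\T$-positive structure, let $\eta$ be as in the introduction, and let $\rho$ be $\T$-positive with current $\mu=\mu_\rho$. In this section $X$ carries its Riemannian metric, and all constants depend only on $\sG$ and $\eta$. On the Weyl chamber of a simple group, every non-zero dominant weight is comparable to the norm. So $i(\mu,\g)$ is comparable both to the translation length of $\rho(\g)$ on $X$ and to $\log|\lambda_1(\rho(\g))|$ computed in the space $W$ of Example \ref{e.main}(3).

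We set $E_\rho(J)=\inf_f\int_S|df|^2$, over smooth equivariant maps $f$. The energy of a map is at least twice its area. Equality is approached by taking for $J$ the conformal class of the pullback metric plus a small Riemannian metric. Hence
\begin{equation}\label{e.areaenergy}
2\Area(\rho)=\inf_JE_\rho(J).
\end{equation}

For a Riemannian metric $\tau$ on $S$, let $\ell_\tau(\g)$ be the least length of a curve in the free homotopy class of $\g$. By \cite[Corollary B]{MGT26}, there is a current $L_\tau$ with $\ell_\tau=i(L_\tau,\cdot)$. This formula extends $\ell_\tau$ to currents. In negative curvature $L_\tau$ is the Liouville current \cite{Ota}. We define
\[
\EL_J(\mu)=\sup_\tau\frac{\ell_\tau(\mu)^2}{\Area(\tau)},
\]
where $\tau$ ranges over the smooth metrics in the conformal class $J$ (compare \cite{MGT21}). We write a conformal metric as a positive function times the hyperbolic length element of $J$, so that $\Area(\tau)=\|\tau\|_2^2$.

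We say that a metric $\sigma$ \emph{dominates} $\mu$ if $\ell_\sigma\geq i(\mu,\cdot)$. We first compare equivariant maps with dominating metrics, and then estimate the area of the latter.

\subsection{Maps and dominating metrics}

\begin{prop}\label{p.maps}
There is a constant $C$ such that the following hold.
\begin{enumerate}
\item If $\sigma$ dominates $\mu$, there is a smooth equivariant $C$-Lipschitz map $(\widetilde S,\sigma)\to X$.
\item For every $J$ and $\eps>0$, there is a negatively curved conformal metric $\sigma$ that dominates $\mu$ and has area at most $CE_\rho(J)+\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Apply Proposition \ref{p.extremal} to $W=\bigwedge^k\mathfrak g$ and to a fixed multiple of the distance of $\sigma$. We get an equivariant, uniformly Lipschitz family of norms.

To a norm with unit ball $K$ associate the Euclidean norm whose dual quadratic form is $\varphi\mapsto\mathrm{vol}(K)^{-1}\int_K\varphi^2$. This is the Binet--Legendre construction \cite{MT}. It is $\GL(W)$-equivariant. Comparing the two integrals for nested balls shows that it is $(\dim W+1)$-Lipschitz for $d_\infty$.

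The Euclidean norms on $W$ form a Hadamard manifold, whose distance is bi-Lipschitz to $d_\infty$, and which contains $X$ as a totally geodesic $\sG$-orbit. Compose with the nearest point projection to $X$, and then mollify equivariantly \cite{Kar}.

(2) We may assume that $\rho$ is reductive, at the cost of positivity, which this part does not use. Indeed, if $\rho$ takes values in a parabolic subgroup, we can replace it by its projection to a Levi factor. This preserves Jordan projections. It does not increase the energy, because the retraction of $X$ along the orbits of the unipotent radical is $1$-Lipschitz and intertwines the two actions.

By Corlette's theorem \cite{Cor} there is an equivariant harmonic map $f$, with energy $E_\rho(J)$. Put $\sigma^2=C(|df|^2+\eps')$. The map $f$ is $C^{-1/2}$-Lipschitz for $\sigma$, so $\sigma$ dominates $\mu$ if $C$ is large enough. Its area is at most $CE_\rho(J)+\eps$ if $\eps'$ is small.

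Since $X$ has non-positive curvature, the Bochner formula shows that the logarithm of the energy density of $f$ is subharmonic in every conformal chart. The logarithm of the density of the hyperbolic metric is strictly subharmonic. So the logarithm of a positive combination of the two densities is strictly subharmonic, which means that $\sigma$ is negatively curved.
\end{proof}

\subsection{The area of dominating metrics}

\begin{prop}\label{p.dominating}
Let $\mu$ be a current with full support, and let $\eps>0$.
\begin{enumerate}
\item Some Riemannian metric of area at most $i(\mu,\mu)+\eps$ dominates $\mu$.
\item For every $J$, some conformal metric of area at most $\EL_J(\mu)+\eps$ dominates $\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
The space of projective currents is compact and $i(\mu,\cdot)$ does not vanish on it. So there are weighted primitive closed curves $wc$, arbitrarily close to $\mu$, with $i(wc,\cdot)\geq i(\mu,\cdot)$.

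Represent $c$ by a smooth immersed curve with only transverse double points, and take a thin immersed annulus around it. Let $\alpha=dh$, where $h$ is a smooth monotone function of the signed distance to the core, equal to $0$ and $1$ near the two boundary components. Each point of $S$ is covered by at most two sheets of the annulus, and we denote by $\alpha_j$ the corresponding forms. A lift of a closed curve $\g$ has to cross every lift of the annulus that it links. Hence
\begin{equation}\label{e.cross}
w\int_\g\sum_j|\alpha_j|\geq i(wc,\g)\geq i(\mu,\g).
\end{equation}

(1) Choose the representative with the minimal number $\frac12i(c,c)$ of double points. Consider the metric tensor $2w^2\sum_j\alpha_j^2+\eps'g_0$, where $g_0$ is a fixed metric. It dominates $\mu$, by \eqref{e.cross} and the Cauchy--Schwarz inequality. As $\eps'\to0$, its area tends to $2w^2\int|\alpha_1\wedge\alpha_2|$. Each double point contributes $1$ to this integral. So the limit is $i(wc,wc)$, which is close to $i(\mu,\mu)$.

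(2) Let $\calA$ be the set of smooth conformal metrics dominating $\mu$. It is convex. Given a smooth $\tau>0$, choose the representative of $c$ with almost minimal $\tau$-length, and put $\sigma=w\sum_j|\alpha_j|+\eps'$. Then $\sigma\in\calA$ by \eqref{e.cross}. If the annulus is thin and $\eps'$ is small, then $\int_S\sigma\tau$ is close to $w\ell_\tau(c)$. Therefore
\begin{equation}\label{e.L1}
\inf_{\sigma\in\calA}\int_S\sigma\tau\le\ell_\tau(\mu)\le\sqrt{\EL_J(\mu)}\,\|\tau\|_2.
\end{equation}
The inequality between the outer terms extends to smooth $\tau\geq0$, by adding a small constant to $\tau$.

To use duality in $L^2$ we need a smoothing operator. Choose vector fields $Y_1,\dots,Y_l$ that span every tangent space of $S$, and let $\phi_a$ be the time one map of $\sum a_jY_j$. Let $T\sigma$ be the average of $\sigma\circ\phi_a$ against a smooth probability density supported near $a=0$. The operator $T$ has a smooth non-negative kernel. If the support is small, then every $\phi_a$ is $(1+\eps')$-bi-Lipschitz. So $(1+\eps')T\calA\subset\calA$, and $T$ has norm at most $1+\eps'$ on $L^2$.

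Let $\tau\geq0$ be the element of least norm in the $L^2$-closure of $T\calA$. For all $\sigma\in\calA$ we have
\[
\|\tau\|_2^2\le\int_S\tau\,T\sigma=\int_S\sigma\,T^*\tau.
\]
Since $T^*\tau$ is smooth, \eqref{e.L1} gives $\|\tau\|_2\le(1+\eps')\sqrt{\EL_J(\mu)}$. Thus $\inf_{\calA}\|\sigma\|_2\le(1+\eps')^2\sqrt{\EL_J(\mu)}$, and $\eps'$ is arbitrary.
\end{proof}

\begin{thm}\label{t.energy}
The ratios $E_\rho(J)/\EL_J(\mu_\rho)$ and $\Area(\rho)/i(\mu_\rho,\mu_\rho)$ are bounded above and below by positive constants depending only on $\sG$ and $\eta$.
\end{thm}

\begin{proof}
A $C$-Lipschitz map from $(\widetilde S,\sigma)$ has area at most $C^2\Area(\sigma)$. Its energy for the conformal class of $\sigma$ is at most $2C^2\Area(\sigma)$. So the upper bounds follow from Propositions \ref{p.maps}(1) and \ref{p.dominating}.

For the lower bounds, fix $J$ and let $\sigma$ be given by Proposition \ref{p.maps}(2). The current $L_\sigma$ corresponds to the Liouville measure of the geodesic flow of $\sigma$, normalized to project to $\pi/2$ times the area form. Approximate this measure by weighted closed $\sigma$-geodesics, and measure their length with a conformal metric $\tau$. This gives $\ell_\tau(L_\sigma)\le\frac\pi2\int_S\sigma\tau$. Since $\sigma$ dominates $\mu$,
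\[
\ell_\tau(\mu)=i(\mu,L_\tau)\le i(L_\sigma,L_\tau)=\ell_\tau(L_\sigma)\le\frac\pi2\,\|\sigma\|_2\|\tau\|_2.
\]
Hence $\EL_J(\mu)\le\frac{\pi^2}4\Area(\sigma)\le\frac{\pi^2}4(CE_\rho(J)+\eps)$. Using domination twice, we also get
\[
i(\mu,\mu)\le i(L_\sigma,\mu)\le i(L_\sigma,L_\sigma)\le\frac\pi2\Area(\sigma)\le\frac\pi2\,(CE_\rho(J)+\eps).
\]
Let $\eps\to0$. In the second inequality, take the infimum over $J$ and use \eqref{e.areaenergy}.
\end{proof}

\section{Degenerations of positive representations}\label{s.deg}

Let $\mu$ be any current, and let $\Omega\subset\HH$ be the complement of the geodesics that are atoms of $\mu$. By Lemma \ref{l.null}, the geodesics through a point of $\Omega$ form a null set. So \eqref{e.dmu} defines a pseudo-metric on $\Omega$. By the \emph{dual space} of $\mu$ we mean its metric quotient. If $\mu$ is a measured lamination, this space contains the vertices of the dual tree.

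\begin{proof}[Proof of Corollary \ref{c.C}]
(1) By Theorem \ref{t.B}, $\Area(\rho_k)/s_k^2$ is uniformly comparable to $i(\mu_{\rho_k},\mu_{\rho_k})/s_k^2$, which converges to $i(\mu,\mu)$. This limit vanishes exactly when $\mu$ is a measured lamination.

(2) Let $F_k$ be the maps of Theorem \ref{t.A}, and fix $x_0\in\HH$. Take an ultralimit of the spaces $(X,d/s_k)$ based at the points $F_k(x_0)$. It is a Euclidean building \cite{KL}, equipped with a Finsler distance.

For all $x,y$, the sequence $d_{\mu_{\rho_k}}(x,y)/s_k$ is bounded. So the actions $\rho_k$ converge to an action on the ultralimit, and the maps $F_k$ converge to an equivariant map $F$. Since $C/s_k\to0$, the distance between $F(x)$ and $F(y)$ is the ultralimit of $d_{\mu_{\rho_k}}(x,y)/s_k$.

The set of geodesics separating $x$ from $y$ is relatively compact, and its boundary consists of geodesics through $x$ or $y$. If $x,y\in\Omega$, this boundary is $\mu$-null. The limit is then $d_\mu(x,y)$.
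\end{proof}

\end{document}
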